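\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{con}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\FPS}{\mathbb A}
\newcommand{\eps}{\epsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{\bf\large Resistance exponent for the random walk trace in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $R_n$ be the effective resistance between the two ends of a simple random walk on $\Z^2$, stopped on leaving the ball of radius $n$, in the network formed by its own edges. We prove that there is $\rho\in[\frac34,\frac54]$ such that, almost surely,
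\[
\lim_{n\to\infty}\frac{\log R_n}{\log n}=\lim_{n\to\infty}\frac{\log E(R_n)}{\log n}=\rho .
\]
We settle the planar resistance case of a conjecture of Shiraishi, and show that the trace of the two-sided non-intersecting walk has spectral dimension $4/(2+\rho)$.
\end{abstract}

\section{Introduction}
\subsection{Introduction}

Let $S$ be a simple random walk on $\Z^2$ from the origin, and let $\tau_n$ be the first time at which $|S|>n$. For a time interval $I$, put a unit resistor on each edge that $S$ crosses during $I$, and write $R_I$ for effective resistance in this network. How fast does
\[
R_n=R_{[0,\tau_n]}(0,S(\tau_n))
\]
grow? The question goes back to Banavar, Harris and Koplik \cite{BHK}; see also \cite{BL}. Its answer governs diffusion on the path.

Two classical bounds are available. Each cut time gives an edge through which all the current passes, and there are about $n^{3/4}$ cut times \cite{La96,LSW}. On the other hand, the current can be sent along the loop-erasure, whose length is about $n^{5/4}$ \cite{Ke,La14}. In dimension $d\ge5$ the resistance is linear in time \cite{Cr}. In dimension four it has a known logarithmic correction \cite{Sh12b,ShW,AOS}.

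In the paper that established the growth exponent of three-dimensional loop-erased random walk, Shiraishi \cite{Sh18a} pointed out that no resistance exponent was known to exist for $d=2,3$, and stated its existence as a conjecture. There has been recent progress for Brownian motion. Cut a Brownian path into blocks of equal duration, and join two blocks when they intersect. B\"aumler and Hutchcroft \cite{BH} obtained distance and resistance exponents for such block graphs, and Shiraishi \cite{Sh26} independently obtained the distance exponent for $d=3$. Both papers leave the random walk open. The obstacle is that a lattice path has contacts which the nearby Brownian path does not have. In the plane there is a second obstacle: a typical small disc is visited by many strands, which lie in parallel.

Our first result is that the planar exponent exists.

\begin{thm}\label{T1}
There is $\rho\in[\frac34,\frac54]$ such that for all $\eps,K>0$,
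\[
P\big(n^{\rho-\eps}\le R_n\le n^{\rho+\eps}\big)\ge 1-C_{\eps,K}\,n^{-K}.
\]
In particular $R_n=n^{\rho+o(1)}$ almost surely, and $E(R_n)=n^{\rho+o(1)}$.
\end{thm}

The same exponent governs all macroscopic pairs of points at once.

\begin{thm}\label{T2}
Let $a,\eps>0$. With probability tending to one,
\[
n^{\rho-\eps}\le R_{[0,n^2]}(x,y)\le n^{\rho+\eps}
\]
for all vertices $x,y$ of $S[0,n^2]$ with $|x-y|\ge an$.
\end{thm}

Now let $(\overline S(k))_{k\in\Z}$ be the two-sided walk of \cite{Sh12a}. It consists of two walks from the origin conditioned never to meet. Let $\overline T_n$ be its $n$-th positive global cut time, and let $\overline R_I$ be resistance in $\overline S(I)$. In \cite{Sh18a} an exponent $\alpha_r(2)$ is defined through the upper growth rate of $\overline R_{[0,\overline T_n]}(0,\overline S(\overline T_n))$. The conjecture in Section 10 of that paper says that this is a true growth rate.

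\begin{thm}\label{T3}
Almost surely $\overline R_{[0,\overline T_n]}(0,\overline S(\overline T_n))=n^{4\rho/3+o(1)}$. Thus the conjecture holds for resistance in two dimensions, and $\alpha_r(2)=4\rho/3$.
\end{thm}

Random walk on the graph $\overline{\mathcal G}$ traced by $\overline S$ was shown to be subdiffusive in \cite{Sh18b}. We obtain its exponents.

\begin{thm}\label{T4}
Consider simple random walk on $\overline{\mathcal G}$ from the origin. For almost every $\overline{\mathcal G}$, its return probability at time $2t$ is $t^{-2/(2+\rho)+o(1)}$, and its mean exit time from the Euclidean ball of radius $r$ is $r^{2+\rho+o(1)}$. In particular the spectral dimension exists and equals $4/(2+\rho)$.
\end{thm}

We do not determine the value of $\rho$, and we do not prove a scaling limit.

\subsection{Some words about the proofs}

We define $\rho$ from Brownian block graphs. Submultiplicativity gives the upper bound for both Brownian motion and $S$. The existence of a Brownian exponent is in the spirit of \cite{BH,Sh26}; we give a short proof for the variant that we need. The work lies in the lower bound, which has three steps.

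First we show that a single strand has resistance exponent $\rho$ between sets, and not only between points. We cut the path into bridges, as Hammersley and Welsh did for self-avoiding walks \cite{HW}. We then use Vir\'ag's beads \cite{Vi} to make the probability close to one.

Next we show that finitely many strands crossing an annulus still have exponent $\rho$. This is the main step. If it failed, the path would contain continua that conduct too well, and a dense enough cloud of Brownian excursions would join them to the boundary of a domain. We show that this happens at no density. The isomorphism with the Gaussian free field (GFF) \cite{Lu,ALS2} shows that near the threshold density such connections are at most barely supercritical, even if a critical loop soup is added. Removing the loops lowers their probability by a fixed power. So the threshold cannot be finite. The use of the loops as an enhancement follows the idea of Aizenman and Grimmett \cite{AG}.

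Finally we pass to the lattice. Around every point, in every long range of scales, the Brownian path either makes a circuit or has an annulus of large resistance. A lattice contact that Brownian motion bypasses only at distance $\ell$ has no circuit around it below scale $\ell$. It is therefore shielded by a resistance of about $\ell^\rho$, which is also the cost of the bypass. In an annulus of radius $r$ only contacts with $\ell\le r^{0.9}$ typically occur, so the argument closes by induction on scales. This last estimate plays the role of Kozma's bound on quasi-loops \cite{Ko}.

\subsection{Structure of the paper}

Section 2 defines $\rho$ and proves the upper bound. Section 3 treats a single strand and Section 4 treats several strands. Section 5 shows that near contacts are harmless. The four theorems are proved in Section 6. Section 7 lists some open questions.

\subsection{Notation}

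We identify $\R^2$ with $\mathbb C$. We write $B(x,r)$ for a closed disc and $A(x;r,R)=\{r\le|z-x|\le R\}$. A \emph{continuum} is a compact connected set. It \emph{crosses} an annulus or a slab if it meets both boundary components. It then has a subcontinuum that crosses and lies inside. A \emph{circuit} in an annulus is a closed curve in it that separates the boundary circles. The \emph{filling} of a compact set $K$ is the union of $K$ and its bounded complementary components. We say that $K$ \emph{surrounds} the subsets of its filling.

We interpolate $S$ linearly, and $W$ is a Brownian motion with the same covariance. The abbreviation \emph{w.o.p.} means with probability at least $1-C_KN^{-K}$ for every $K$. We use two standard facts, the first from \cite{KMT}.
\begin{itemize}
\item[(S1)] One can couple $S$ and $W$ so that w.o.p. $|S-W|\le(\log N)^2$ on $[0,N]$.
\item[(S2)] W.o.p. the following holds for both $S$ and $W$ and all integers $\ell\le N$. If $[0,N]$ is cut into intervals of length $\ell^2$, each piece of the path has diameter at most $\ell\log N$, and each disc of radius $10\ell$ meets at most $(\log N)^3$ pieces.
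\end{itemize}

We measure the resistance of a plane set by a discrete extremal length. Let $\gamma$ be a random compact set with law $\nu$. This randomness is auxiliary: the walk or Brownian motion is held fixed. The \emph{profile} of $\gamma$ at mesh $\eps$ is the vector $(\nu(\gamma\cap Q\ne\emptyset))_Q$, indexed by the closed squares of the grid $\eps\Z^2$. Its $\ell^2$ norm is $\|\gamma\|_\eps$, and $\|\gamma\|_\eps^2$ is the \emph{energy}. For a closed set $T$ and an annulus or slab $A$, let $\Lambda_\eps(A;T)$ be the least energy of a random continuum in $T$ that crosses $A$. It is infinite if there is no crossing. The following properties are immediate from the definition and the Cauchy--Schwarz inequality.
\begin{itemize}
\item[(E1)] The norm is subadditive under unions and convex under mixtures.
\item[(E2)] A $K$-bi-Lipschitz map, or a change of mesh by a factor at most $K$, changes the norm by a factor at most $CK^4$.
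\item[(E3)] If $\gamma\subset T$ is a continuum that crosses $A$ with $\nu$-probability $q$, then the squares meeting $A$ contribute at least $q^2\Lambda_\eps(A;T)$ to its energy.
\end{itemize}

\section{The exponent and the upper bound}

In this section we define $\rho$ and show that it bounds all resistances from above.

\subsection{Block graphs}

Let $X$ be $W$ or $S$, and let $I$ be an interval with integer endpoints. Its \emph{blocks} are the sets $X[i-1,i]$ with $[i-1,i]\subset I$, indexed by $i$. Two blocks are adjacent if they intersect. A random set $\Gamma$ of blocks has energy $\|\Gamma\|^2=\sum_i\nu(i\in\Gamma)^2$. For two blocks, consider the least energy of a random connected set of blocks of $I$ containing both. Let $F(I)$ be this quantity for the first and last blocks, and let $D(I)$ be its maximum over all pairs. Put $D_N=D([0,N])$, so that $1\le D_N\le N$. Both $F$ and $D$ are subadditive under concatenation of intervals, since different intervals use different indices.

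\begin{lem}\label{coarse}
Cut $[0,mN]$ into intervals $I_1,\dots,I_m$ of length $N$. Let $g$ be the quantity $D_m$ for the path $t\mapsto X(Nt)$. Then for every $L\ge0$,
\[
D_{mN}\le Lg+\sum_{k=1}^m(D(I_k)-L)_+ .
\]
\end{lem}

\begin{proof}
Given two blocks, join the intervals containing them by a random self-avoiding path of the coarse graph, with energy at most $g$. Let $q_k$ be the probability that it uses $I_k$. Inside $I_k$, join the entry block to the exit block in the optimal way. By convexity $I_k$ contributes at most $q_k^2D(I_k)$. Now use $q_k\le1$ and $\sum q_k^2\le g$.
\end{proof}

By (S2) and Cauchy--Schwarz, w.o.p. the following hold for all $I\subset[0,N]$.
\begin{itemize}
\item[(B1)] For $W$, passing from a random connected set of blocks to their union, or from a random continuum to the blocks meeting it, multiplies the energy by at most $(\log N)^6$. Continua are measured here at mesh $1$.
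\item[(B2)] For $S$, we have $R_I(x,y)\le(\log N)^3D(I)$ for all vertices $x,y$.
\end{itemize}
For (B2), take a path from $x$ to $y$ in the random set of edges and apply Thomson's principle to its mean flow.

\subsection{Submultiplicativity}

For $X=W$ put $a_j=E(D_{2^j})$, and define
\[
\rho=2\liminf_{j\to\infty}\frac1j\log_2\max_{i\le j}a_i\ \in[0,2].
\]
Rosenthal's inequality for nonnegative i.i.d. variables says that
\begin{equation}\label{ros}
\|Y_1+\dots+Y_m\|_p\le C_p\big(mE(Y_1)+m^{1/p}\|Y_1\|_p\big).
\end{equation}
Apply it to the subadditivity of $D$, with $m$ a power of two such that $m^{1/p}\ge C_p$. Iteration gives, for $W$,
\begin{equation}\label{mom}
\|D_{2^j}\|_p\le C_p'\sum_{i\le j}2^{2(j-i)/p}a_i .
\end{equation}

\begin{prop}\label{upper}
For both $W$ and $S$ and every $p$, we have $\|D_N\|_p\le N^{\rho/2+o(1)}$. Hence for each $\eps>0$, w.o.p. $D(I)\le N^\eps|I|^{\rho/2}$ for all $I\subset[0,N]$. Moreover $\rho\ge\frac34$.
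\end{prop}

\begin{proof}
Fix $\eta>0$ and $p\ge1+1/\eta$. By \eqref{mom} there are arbitrarily large $m$ for which the Brownian $D_m$ has $L^p$ norm at most $m^{\rho/2+4\eta}$.

For $W$, the variable $g$ of Lemma \ref{coarse} has the law of $D_m$. For $S$, its norm is at most twice that of the Brownian $D_m$ once $N$ is large. Indeed, when a Brownian block first hits an earlier, non-consecutive block, it makes arbitrarily small circuits around the point of contact. So the intersection persists under small uniform perturbations, and Donsker's theorem applies.

Take $L=m^\eta\|D_N\|_p$. Then $E(D_N-L)_+\le\|D_N\|_p/m$. Lemma \ref{coarse} and \eqref{ros} give
\[
\|D_{mN}\|_p\le\big(2m^{\rho/2+5\eta}+C_p+C_pm^{1/p}\big)\|D_N\|_p\le m^{\rho/2+6\eta}\|D_N\|_p
\]
for large $m$ and $N\ge N_0(m)$. Iterate along $N_0m^k$, and use subadditivity for the other values of $N$. This proves the first claim, and Markov's inequality gives the second. The last follows from (B2), because $S[0,N]$ has on average at least $cN^{3/8}$ cut times \cite{La96,LSW}.
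\end{proof}

\section{Resistance of a single strand}

A Brownian piece usually winds around its own endpoints, so the rest of the path must cross it and may short-circuit it. In this section we find pieces that can be isolated and still have exponent $\rho$. Throughout, $X$ is the Brownian excursion from $0$ to $\infty$ in the upper half-plane $\HH$.

\subsection{Bridges}

\begin{prop}\label{slab}
There are $c>0$ and $R>1$ such that, for every $s<\rho$,
\[
\liminf_{\eps\to0}P\big(\Lambda_\eps(\{1\le\im z\le R\};X)\ge\eps^{-s}\big)\ge c .
\]
\end{prop}

\begin{proof}
Call $j$ a \emph{record} if $a_i\le2^{-(j-i)/4}a_j$ for all $i\le j$. We have $\max_{i\le j}a_i=2^{\rho j/2+o(j)}$ and $\rho/2>1/4$. So the maximizer $j'\le j$ of $a_i2^{-i/4}$ is a record with $j'=j-o(j)$ and $a_{j'}=2^{\rho j/2+o(j)}$. By (E2), it suffices to find a lower bound $a_j/j^C$ at mesh $2^{-j/2}$ for these records.

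Fix a large record $j$. Rescale $W[0,2^j]$ to the time interval $[0,1]$, so that blocks have duration $2^{-j}$. No constant below depends on $j$. By \eqref{mom},
\[
\|D_{2^i}\|_{16}\le C2^{-(j-i)/4}a_j\qquad(i\le j).
\]
Let $M_\kappa$ be the maximum of $D(J)$ over intervals $J\subset[0,1]$ of length at most $\kappa$. Such an interval is a concatenation of dyadic ones, at most two of each length. Hence
\begin{equation}\label{small}
E(M_\kappa)\le C\kappa^{1/8}a_j .
\end{equation}

The Paley--Zygmund inequality gives $P(D([0,1])\ge a_j/2)\ge c$. If $[0,1]$ is cut into intervals $I_k$ of length $\kappa$, then $D([0,1])\le2M_\kappa+\sum F(I_k)$. So \eqref{small} gives a fixed dyadic interval $I$ and $c_1>0$ with
\[
P(F(I)\ge c_1a_j)\ge c_1 .
\]

Call $[u,v]$ a \emph{bridge} if $\im W$ attains its minimum and maximum on $[u,v]$ only at the two endpoints. Almost surely the interior of $I$ is a concatenation of bridges that accumulate only at the ends of $I$. To see this, start with the interval between the minimum and the maximum on $I$. Then take alternate extrema of what remains on each side.

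Call $[u,v]$ \emph{$\kappa$-exposed} if, possibly after reflection in the real axis, there are levels $a<b$ with
\[
\im W(u)<a,\quad \im W>a\text{ on }[u+\kappa,v],\qquad \im W(v)>b,\quad \im W<b\text{ on }[u,v-\kappa].
\]
A bridge is $\kappa$-exposed for each $\kappa$, and it remains so when its endpoints are moved slightly. For an interval $J$, let $G(J)$ be the least energy of a random connected set of its blocks that includes a block from its first $\kappa$ units of time and one from its last. The triangle inequality gives $F(J)\le3G(J)+6M_\kappa$.

Now choose constants in order. First choose $\kappa_1$ so small that $2M_{\kappa_1}\le c_1a_j/4$ with probability at least $1-c_1/4$. Next choose $k_0$ so that, with probability at least $1-c_1/8$, the interval $I$ consists of two intervals shorter than $\kappa_1$ and at most $k_0$ bridges. Then choose a dyadic $\kappa$ with $6k_0M_\kappa\le c_1a_j/4$ with probability at least $1-c_1/4$. Finally round the division points to a dyadic grid so fine that, except with further probability $c_1/8$, the end intervals stay shorter than $\kappa_1$ and the bridges stay $\kappa$-exposed.

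With probability at least $c_1/4$, one of the rounded bridges has $G\ge ca_j$. There are boundedly many possible intervals. So for one deterministic interval $J$, from a fixed finite list, there is probability at least $c$ that $J$ is $\kappa$-exposed without reflection and $G(J)\ge ca_j$. A continuum in $W(J)$ that crosses the slab $\{a\le\im z\le b\}$ meets both end portions of $W(J)$. By (B1), this slab has $\Lambda_{2^{-j/2}}\ge a_j/j^C$ on an event of probability at least $c$.

The increments of $X$ on $[1,1+|J|]$ have a law equivalent to Wiener measure. Given exposed increments, there is positive probability that, after translating the levels accordingly, $a>1$, the past of $X$ stays below $a$, and its future stays above $b$. This probability does not depend on $j$. So the favourable event, with this placement, has probability at least some $c'>0$. Choose $R$ so that $b\ge R$ has probability at most $c'/2$. On the remaining event, each crossing of $\{1\le\im z\le R\}$ in $X$ contains a crossing of $\{a\le\im z\le b\}$ in $X[1,1+|J|]$.
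\end{proof}

\subsection{Beads}

We recall the following from \cite[Sections 1 and 5]{Vi}. The cut times of $X$ carry a local time, with strictly increasing inverse $t(u)$, $u\ge0$. Put $X_{u,v}=X[t(u),t(v)]$. Pull $X_{u,v}$ back by the normalized conformal map from $\HH$ onto the unbounded component of $\HH\setminus X[0,t(u)]$. The result has the law of $X_{0,v-u}$, and these paths are independent for disjoint intervals. The law of $X_{0,v}$ depends on $v$ only through a dilation.

\begin{prop}\label{bead}
Let $u<v$ and $s<\rho$. With probability tending to one as $\eps\to0$, every random continuum in $X_{u,v}$ that joins its two endpoints has energy at least $\eps^{-s}$ at mesh $\eps$.
\end{prop}

\begin{proof}
Divide $[u,v]$ into $k$ equal parts, and let $X^1,\dots,X^k$ be the independent pulled-back paths. Fix $s'\in(s,\rho)$. By Proposition \ref{slab} and scaling, there is a thin horizontal slab $A\subset\HH$ with the following property. For small $\eps$, with probability at least $c/2$, the path $X^i$ ends above $A$ and $\Lambda_\eps(A;X^i)\ge\eps^{-s'}$.

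A continuum joining the ends of $X_{u,v}$ passes through all the intermediate cut points. So it contains the image of a continuum joining the ends of each $X^i$. The conformal map is bi-Lipschitz on the compact set $X^i\cap A$, with a constant that does not depend on $\eps$. By (E2), the probability of failure is at most $(1-c/2)^k+o(1)$. Let $k\to\infty$.
\end{proof}

\section{Resistance across an annulus}

The goal of this section is Theorem \ref{rsw}, which says that strands in parallel do not lower the exponent. We argue by contradiction, using Poisson processes of excursions and loops.

\subsection{Conducting continua}

\begin{thm}\label{rsw}
Let $A$ be an annulus and $s<\rho$. Let $T$ be the union of finitely many independent Brownian paths, each started outside $A$ and stopped at an almost surely finite time. Then
\[
P(\Lambda_\eps(A;T)\ge\eps^{-s})\to1\qquad\text{as }\eps\to0 .
\]
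\end{thm}

Fix $s<\rho$ and any sequence of meshes $\eps_k\to0$. After passing to a subsequence, the conclusion of Proposition \ref{bead} holds almost surely for all large $k$, for each rational pair $u<v$. Call an annulus $A$ \emph{resistive} for $T$ if
\[
\liminf_{k\to\infty}\frac{\log\Lambda_{\eps_k}(A;T)}{\log(1/\eps_k)}\ge s .
\]
Let $U_r(T)$ be the union of the open discs, with rational centre $y$ and rational radius $r'<r$, for which $A(y;r',r)$ is resistive. This open set increases with $r$. A compact set $K\subset T$ is \emph{conducting} for $T$ if it avoids $U_r(T)$ for some $r>0$. We use the following properties.
\begin{itemize}
\item[(C1)] Compact subsets and finite unions of conducting sets are conducting.
\item[(C2)] Let $K$ be conducting for $T$, and let $f$ be analytic with $f'\ne0$ on a neighbourhood $V$ of $K$. Then $f(K)$ is conducting for any closed set containing $f(T\cap V)$.
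\end{itemize}
The second follows from (E2) by pulling small annuli back with local inverses of $f$. In particular the notion is local, monotone in $T$ and conformally invariant. For a locally finite family of paths, whether $K$ is conducting depends only on the paths that meet $K$. The events below are formed from analytic sets by countable operations, so they are measurable after completion.

We will disprove the following hypothesis.
\begin{itemize}
\item[(H)] With positive probability, $W[0,1]$ contains a conducting continuum with more than one point.
\end{itemize}
The first lemma does not use (H).

\begin{lem}\label{tube}
Let $J$ be a sufficiently short interval. Start a Brownian motion uniformly on $\{1/4\}\times J$ and stop it on $\{\re z=3/4\}$. With positive probability it stays in $(1/8,3/4]\times J$ and contains no conducting continuum that crosses $\{1/3\le\re z\le2/3\}$.
\end{lem}

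\begin{proof}
Let $u>0$ be a continuity point of $t(\cdot)$ and put $x=X(t(u))$. Given $r$, choose rationals $u_1<u_2<u<u_3<u_4$ with $X_{u_1,u_4}\subset B(x,r/2)$. Close to $x$, the path $X$ coincides with $X_{u_2,u_3}$. A continuum from there to distance $r$ must traverse $X_{u_1,u_2}$ or $X_{u_3,u_4}$. So $x\in U_r(X)$ for every $r$.

Map $\HH$ conformally onto $\R\times J$, so that $X$ runs from left to right. As $|J|\to0$, the following has probability tending to one, by scaling. The path does not return to $\re z=1/8$ after reaching $1/4$, nor to $1/3$ after reaching $0.45$, and it has a cut point as above between its first visits to $0.45$ and $0.55$. Every crossing contains this cut point, so no crossing is conducting. The part of the path between $1/4$ and $3/4$ is absolutely continuous with respect to the Brownian motion in the statement.
\end{proof}

\begin{lem}\label{marker}
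Assume {\rm(H)}. Let $Q$ be a closed rectangle and $V$ a neighbourhood of it. Consider a Poisson process of paths whose intensity has the following property. For every short duration, each set of paths in $V$ of positive Wiener measure (with Lebesgue starting point) occurs as a subpath with positive intensity. Then, with positive probability, the union of finitely many paths of the process contains a conducting continuum in $V$ that surrounds $Q$.
\end{lem}

\begin{proof}
Let $K$ be given by (H). It is not a line segment, since $W[0,1]$ contains none \cite{Pe}. So $K-K$ has an interior point \cite{BJJ}. Here is the short proof. Take independent vectors $e_1,e_2\in K-K$. For every $z$, the periodic connected sets $K+\Z e_1$ and $z+K+\Z e_2$ intersect. So countably many translates of $K-K$ cover the plane, and Baire's theorem applies.

Hence some deterministic $v\ne0$ lies in $K-K$ with positive probability. Put $f(z)=e^{2\pi iz/v}$. The set $K+\Z v$ is connected, so $f(K)$ separates $0$ from $\infty$. It is conducting for $f(W[0,1])$, which is the range of a Brownian motion up to a finite time.

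By scaling and translation, there is $c>0$ such that for every $y$ and $r$, a set of paths of positive Wiener measure lies in $B(y,r)$ and contains a conducting continuum surrounding $B(y,cr)$. These paths have a fixed duration proportional to $r^2$. Cover $Q$ by finitely many discs $B(y,cr)$, with $y\in Q$ and $r$ small. With positive probability the process supplies a continuum for each. The union of their fillings is a continuum containing $Q$. Its outer boundary is a continuum, and is conducting by (C1).
\end{proof}

\subsection{Lowering the boundary height}

In a simply connected domain $\Omega$, let $\mu$ be the Brownian excursion measure, and let $\Xi_h$ be a Poisson process of intensity $h^2\mu/2$. Let $\mathcal L$ be an independent loop soup of intensity $1/2$, that is, of central charge one. We use the normalizations of \cite{ALS2} and put $\lambda=\sqrt{\pi/8}$. We identify a family of paths with the union of their ranges in $\Omega$. We need three known facts.
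\begin{itemize}
\item[(F1)] On a metric graph with boundary, the total local time of $\Xi_h$ and $\mathcal L$ has the law of $\phi^2/2$, where $\phi$ is the GFF with boundary value $h$. This field has the strong Markov property \cite{Lu}, \cite[Section 2]{ALS2}.
\item[(F2)] Under metric graph approximation of a domain, $\Xi_h$ and $\mathcal L$ converge to their continuum versions. The set of points joined to the boundary within $\{\phi\ge h-\delta\}$ converges in law, in the Hausdorff metric, to the first passage set $\FPS_\delta$. This closed set is conformally invariant and connected to the boundary \cite[Section 4]{ALS2}.
\item[(F3)] Let $0<\delta<2\lambda$. Between two given boundary points, $\FPS_\delta$ contains a level line $\zeta$ with the law of $\mathrm{SLE}_4(-\delta/\lambda;\delta/\lambda-2)$. A component to the left of $\zeta$ is bounded by an arc of $\zeta$ and an arc of $\partial\Omega$. In it, a second level line joins the ends of these arcs without otherwise touching the arc of $\zeta$. The region between the second line and that arc is disjoint from $\FPS_\delta$. See \cite[Section 6]{ASW}, \cite[Section 3.2.1]{AS} and \cite[Section 4]{ALS1}.
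\end{itemize}

The \emph{cluster} of a point is the union of the conducting continua through it. Consider the following property.
\begin{itemize}
\item[$\mathsf P(h)$:] Almost surely, for every compact $K\subset\Omega$, the union of the conducting continua of $\Xi_h$ that meet $K$ is relatively compact in $\Omega$.
\end{itemize}
It does not depend on $\Omega$. It holds for $h=0$, and it passes to smaller $h$.

\begin{prop}\label{dom}
Suppose that $\mathsf P(h)$ holds, and let $h'=h+\delta>h$. One can couple $(\Xi_{h'},\mathcal L)$ with $\FPS_\delta$ so that the following holds almost surely. For every finite $\mathcal F\subset\mathcal L$, each cluster of $\Xi_{h'}\cup\mathcal F$ is either contained in $\FPS_\delta$ or relatively compact in a component of $\Omega\setminus\FPS_\delta$.
\end{prop}

\begin{proof}
Take $\Omega$ to be a square, with metric graph approximations $\Omega_n$. Let $L$ be the total local time of $\Xi_{h'}$ and $\mathcal L$ on $\Omega_n$. Let $A_n$ be the closed union of the components of $\{L>h^2/2\}$ that meet the boundary. By (F1), it is the first passage set of the field at level $h$. Let $T_n$ be the closed union of the paths that meet $A_n$.

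We claim that, given $A_n$, the set $T_n\setminus A_n$ has the law of $\Xi_h$ in $\Omega_n\setminus A_n$. We use an argument of Qian and Werner \cite{QW}. For an open set $U$ containing the boundary, the event $\{A_n\subset U\}$ is determined by the paths that meet $\overline U$. So, given $A_n$ and the paths meeting it, the other loops form a loop soup in $\Omega_n\setminus A_n$. On the other hand, given $A_n$, the field outside it is a GFF with boundary value $h$. By (F1), $L$ is distributed there as the local time of $\Xi_h$ plus that of an independent loop soup. Cancel the loop soup factor in the two expressions for the conditional Laplace transform of $L$. The paths meeting $A_n$ then have the same local time law outside $A_n$ as $\Xi_h$. Taking supports proves the claim.

Pass to a subsequence and a coupling in which the paths converge, $A_n\to\FPS_\delta$, and $T_n\to T_\infty$ in the Hausdorff metric. Let $O$ be a component of $\Omega\setminus\FPS_\delta$. It is simply connected, and the corresponding components of $\Omega_n\setminus A_n$ converge to it. The excursions meeting any compact subset of $O$ converge in law. So, given $\FPS_\delta$, the set $T_\infty\cap O$ has the law of $\Xi_h$ in $O$.

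Every excursion of $\Xi_{h'}$ lies in $T_\infty$. So does every loop that meets $\FPS_\delta$. Indeed, a Brownian loop that meets a fixed connected set of positive diameter makes arbitrarily small circuits around a point of it. Its approximations then meet all close connected approximations of that set. So the mass of loops of diameter at least $\eps$ that avoid $A_n$ but come within $\eta$ of it tends to zero as $n\to\infty$ and then $\eta\to0$. Since the loops avoiding $A_n$ are conditionally Poisson, none of them converges to a loop meeting $\FPS_\delta$.

Thus $(\Xi_{h'}\cup\mathcal F)\cap O\subset T_\infty$ outside a compact set $K\subset O$. Enlarge $K$ so that its interior contains this exceptional part and a given point $x\in O$. By $\mathsf P(h)$, the conducting continua of $T_\infty\cap O$ that meet $K$ lie in the interior of a compact set $K'\subset O$, which we take to be a neighbourhood of $K$. A conducting continuum of $\Xi_{h'}\cup\mathcal F$ through $x$ that leaves $K'$ would have a subcontinuum from $\partial K$ to $\partial K'$ that is conducting for $T_\infty$. So the cluster of $x$ lies in $K'$.
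\end{proof}

From now on we work in $\HH$ and put $I_0=[-\frac12,\frac12]$.

\begin{lem}\label{barrier}
Let $0<\delta<\lambda$. With probability at least $1-C_\delta R^{-(1-\delta/\lambda)^2}$, both of the following hold.
\begin{itemize}
\item[\rm(a)] $\FPS_\delta\cup\R$ contains a curve in $B(0,R)$ that starts on $\R$ and enters $\HH$.
\item[\rm(b)] The connected subsets of $\FPS_\delta\cap\HH$ that meet $\{|z|\ge R\}$ are at a uniformly positive distance from $I_0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\zeta$ be the level line from $-1$ to $1$, and suppose that it lies in $\{|z|<R\}$. Then (a) holds. The unbounded component $H$ of $\HH\setminus\zeta$ lies to the left of $\zeta$. By (F3), the closure of $\FPS_\delta\cap H$ meets the arc $\zeta\cap\partial H$ only at its two real ends, which lie outside $(-1,1)$. So $\FPS_\delta\cap H$ is open and closed in $\FPS_\delta\cap\HH$, and its closure misses $I_0$. This gives (b).

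It remains to bound the size of $\zeta$. Put $a=\delta/\lambda$. The weights sum to $-2$. So until it separates $1$ from $\infty$, the curve is an $\mathrm{SLE}_4(-a;a-2)$ aimed at $\infty$ \cite{SW}. Afterwards it stays in the filled hull. Let $g_t$ be the Loewner maps, $\xi$ the driving function, and $V^L,V^R$ the force points. Put
\[
x=g_t(1)-\xi,\qquad y=\xi-V^L,\qquad \sigma=x+y,\qquad \theta=x/\sigma .
\]
We stop when $x$ hits zero. The diameter of the hull is at most $C\sigma$. For a standard Brownian motion $\beta$,
\[
dx=\Big(\frac2x+\frac ay-\frac{2-a}{V^R-\xi}\Big)dt-2\,d\beta,\qquad d\sigma=\Big(\frac2x+\frac2y\Big)dt .
\]
Since $V^R-\xi\le x$, the drift of $x$ is at most $a(1/x+1/y)$. With $u=\log\sigma$, the drift of $\theta$ is at most $(a/2-\theta)\,du$, and its quadratic variation is $2\theta(1-\theta)\,du$. Put $p=1-a$ and $\psi(\theta)=\theta^p+a/(2p)$. Then
\[
\theta(1-\theta)\psi''+(a/2-\theta)\psi'+p^2\psi=\tfrac12pa\,(1-\theta^{p-1})\le0 .
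\]
As $\psi$ is increasing, $\sigma^{p^2}\psi(\theta)$ is a positive local supermartingale. Since $\psi\ge a/(2p)$, the probability that $\sigma$ reaches $cR$ is at most $C_\delta R^{-p^2}$.
\end{proof}

Let $E_t$ be the event that, for every $\eps>0$, some conducting continuum of $\Xi_{h'}$ meets both $\{|z|\ge e^t\}$ and the $\eps$-neighbourhood of $I_0$. Let $E_t^+$ be the event that, for some finite $\mathcal F\subset\mathcal L$, a cluster of $\Xi_{h'}\cup\mathcal F$ meets $\{|z|\ge e^t\}$ and accumulates at a point of $I_0$.

We identify $\HH$ with the strip $\Sigma=\R\times(0,\pi)$ by the logarithm. An \emph{$\eta$-flat crossing} of an interval $J$ is a conducting continuum that crosses $\{\re z\in J\}$ and stays within distance $\eta$ of one side of $\Sigma$.

\begin{cor}\label{crit}
Suppose that $\mathsf P(h)$ holds, $0<\delta<\lambda$ and $h'=h+\delta$. Then
\begin{equation}\label{plus}
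P(E_t^+)\le C_\delta\,e^{-(1-\delta/\lambda)^2t}.
\end{equation}
For each interval $J$, the probability that $\Xi_{h'}$ has an $\eta$-flat crossing of $J$ tends to zero as $\eta\to0$.
\end{cor}

\begin{proof}
The cluster in $E_t^+$ is not relatively compact, so it lies in $\FPS_\delta$. Lemma \ref{barrier}(b) gives \eqref{plus}.

For the second claim, translate and scale the lemma so that its disc of radius $R$ lies between the ends of $J$, on the relevant side of $\Sigma$. For small $\eta$, a flat crossing meets the curve in (a), so it lies in $\FPS_\delta$. It also passes close to the image of $I_0$ and leaves the disc. This contradicts (b). So the limiting probability is at most $C_\delta R^{-(1-\delta/\lambda)^2}$ for every $R$.
\end{proof}

\subsection{A strict improvement}

In this subsection we assume (H), and show that $E_t$ is exponentially less likely than $E_t^+$. Put $h_*=\sup\{h:\mathsf P(h)\text{ holds}\}$.

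\begin{lem}\label{finite}
Under {\rm(H)}, $h_*<\infty$.
\end{lem}

\begin{proof}
In $\HH$ let $Q=[0,1]\times[1,2]$. Call $Q$ open if the excursions whose highest point lies in $[0,1)\times[4,8)$ contain a conducting continuum that surrounds $Q$ within distance $1/10$. This has positive probability by Lemma \ref{marker}. By superposition, the probability tends to one as $h\to\infty$. Make the same definition for the images of $Q$ under $z\mapsto2^{-m}(z+k)$. These events use disjoint classes of excursions, so they are independent. The continua of an open square and of an open square just below it intersect, since their fillings meet and neither contains the other. For large $h$, percolation on the binary tree gives an infinite open branch with positive probability. Then $\mathsf P(h)$ fails.
\end{proof}

Fix $h_1=h_*+\lambda/2$. By Corollary \ref{crit}, flat crossings are unlikely at height $h_1$, and hence uniformly for $h'\le h_1$. The constants in the rest of this subsection are uniform in such $h'$.

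Work in $\Sigma$. An excursion is \emph{long} if it meets two of the lines $\ell_k=\{\re z=k\}$, $k\in\Z$, and \emph{short} otherwise. Cut a long excursion at its first visit to a line, and at each later visit to a line other than the last one visited. The sequences of cutting points form the \emph{skeleton}. A piece has \emph{index} $k$ if it starts on $\ell_k$, or if it is an initial piece ending on $\ell_k$. A short excursion has as index the least $k$ for which it lies in $\{|\re z-k|<1\}$.

Everything of index $k$ lies in $\{|\re z-k|\le1\}$. Given the skeleton, the pieces and the families of short excursions of each index are independent. Let $N_k$ be the number of pieces of index $k$, and put $Z_k=\{k+\frac13\le\re z\le k+\frac23\}$.

\begin{lem}\label{kill}
For each $M$ there is $p>0$ such that, on $\{N_k+N_{k+1}\le M\}$, the conditional probability given the skeleton that no conducting continuum crosses $Z_k$ is at least $p$.
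\end{lem}

\begin{proof}
Choose $\eta_0<1/2$ so that an $\eta_0$-flat crossing of $Z_k$ has probability at most $1/2$. The short excursions that meet $Z_k$ and go farther than $\eta_0$ from $\partial\Sigma$ have finite mass. So with probability at least $c$ there are none of them, and the other short excursions make no flat crossing.

Now consider the pieces. In a fixed rectangle of height $\pi$, the exit density from a point $z$ on an interior vertical segment to a point $w$ on a vertical side is comparable to $\sin(\im z)\sin(\im w)$. Hence a piece that joins two lines other than the pair $\ell_k,\ell_{k+1}$ avoids $Z_k$ with probability at least $c$, whatever its endpoints. A final piece also avoids $Z_k$ with probability at least $c$. An initial piece arrives from the side away from $Z_k$ with probability $1/2$, by symmetry.

To the pieces joining $\ell_k$ and $\ell_{k+1}$ assign disjoint short closed intervals $J\subset[1,2]$. Ask such a piece to reach the first quarter of the cell at a height in its interval, and to behave as in Lemma \ref{tube} up to the third quarter. Ask it then to finish without returning to $Z_k$. The same kernel estimate shows that this has probability at least $c_M$, uniformly in the endpoints.

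When all this happens, the trace in $Z_k$ splits into two boundary layers and disjoint tubes. None contains a conducting crossing.
\end{proof}

Let $t=9n$, and consider the \emph{sections} $\{b\le\re z\le b+9\}$ with $b=0,9,\dots,t-9$. Call a section \emph{nice} if $N_{b+4}+N_{b+5}\le M$ and neither of its test intervals $[b+1,b+2]$ and $[b+7,b+8]$ has an $\eta$-flat crossing.

\begin{lem}\label{nice}
One can choose $M$ and $\eta$ so that, with probability at least $1-3e^{-2t}$, at least $n/2$ sections are nice.
\end{lem}

\begin{proof}
We use the exponential formula for Poisson sums. Let $V$ be the number of pieces of a long excursion with index in $[0,t]$. The excursions crossing a given unit cell have finite mass. After such a crossing, each further piece is the last with probability at least $c$. So $\mu(V\ge j)\le Cte^{-cj}$. For large $M$, the condition on $N_k$ therefore fails in more than $n/10$ sections with probability at most $e^{-2t}$.

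Next line both sides of $\Sigma\cap\{0\le\re z\le t\}$ with closed squares of side $1/m$. Let $V'$ be the number of these met by a long excursion. The excursions that visit this region at distance at least $1/m$ from their starting point have mass at most $Cmt$. Before the first such visit they meet boundedly many squares. Afterwards, at each new square they have probability at least $c$ of ending within distance $2/m$. Thus
\[
\mu(V'\ge j)\le Ct\min\{1,me^{-cj}\}\le Ct\sqrt m\,e^{-cj/2},
\]
with constants independent of $m$. So the sum of $V'$ over the process exceeds $mn/10$ with probability at most $\exp(Ct\sqrt m-cmn)$. For large $m$ this is at most $e^{-2t}$. Outside this event, in all but $n/10$ sections, each side of each test interval has a square that no long excursion meets.

If such a section has an $\eta$-flat crossing of a test interval, with $\eta<1/m$, then the short excursions alone make a flat crossing of one of $2m$ intervals of length $1/m$. These events are independent for different sections, and their probability tends to zero with $\eta$. For small $\eta$, they occur in more than $n/10$ sections with probability at most $e^{-2t}$.
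\end{proof}

\begin{prop}\label{gain}
Under {\rm(H)} there is $c_0>0$ such that, for all $h'\le h_1$ and $t\in9\mathbb N$,
\[
P(E_t)\le3e^{-2t}+Ce^{-c_0t}P(E_t^+).
\]
\end{prop}

\begin{proof}
Call a section \emph{marked} if finitely many loops of $\mathcal L$ lying in its interior contain a conducting continuum that surrounds $[b+1,b+8]\times[\eta,\pi-\eta]$. The marks are independent of each other and of $\Xi_{h'}$. They have a common probability $q>0$, by Lemma \ref{marker}.

Let $\mathcal H$ be generated by the skeleton and by everything whose index is not of the form $b+4$ or $b+5$. The set $\mathcal N$ of nice sections is $\mathcal H$-measurable.

For a nonempty set $\mathcal J\subset\mathcal N$, remove the gaps $\{b+2<\re z<b+7\}$ of the sections in $\mathcal J$ from $\{\re z\le t\}$. Let $E_{\mathcal J}$ be the following event. Each remaining bounded stretch is crossed by a conducting continuum. Also, for every $\eps$, the leftmost stretch contains a conducting continuum from the $\eps$-neighbourhood of $I_0$ to its right end.

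The event $E_t$ implies $E_{\mathcal J}$, and also a conducting crossing of $Z_{b+4}$ for each section in $\mathcal J$. Given $\mathcal H$, these events depend on disjoint sets of independent variables. By Lemma \ref{kill},
\[
P(E_t\mid\mathcal H)\le(1-p)^{|\mathcal J|}P(E_{\mathcal J}\mid\mathcal H).
\]

Suppose that $E_{\mathcal J}$ holds and the sections in $\mathcal J$ are marked. A crossing of a stretch is not flat in the adjacent test intervals. So it enters the surrounded rectangles, and meets the continua surrounding them. All these continua then belong to one cluster, and $E_t^+$ holds. Sum over the possible sets $\mathcal J$ of marked nice sections:
\begin{align*}
P(E_t^+\mid\mathcal H)&\ge\sum_{\emptyset\ne\mathcal J\subset\mathcal N}q^{|\mathcal J|}(1-q)^{|\mathcal N|-|\mathcal J|}(1-p)^{-|\mathcal J|}P(E_t\mid\mathcal H)\\
&\ge\big((1+pq)^{|\mathcal N|}-1\big)P(E_t\mid\mathcal H).
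\end{align*}
Lemma \ref{nice} finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{rsw}}

Assume (H). Choose $h\le h_*<h'\le h_1$ such that $\mathsf P(h)$ holds and $\delta=h'-h$ satisfies $\delta<\lambda$ and $(1-\delta/\lambda)^2+c_0>1$. By \eqref{plus} and Proposition \ref{gain}, $P(E_t)=o(e^{-t})$.

Work in the unit disc, and fix a compact set $K$. Suppose that conducting continua meeting $K$ come arbitrarily close to the boundary. Then they come arbitrarily close to some boundary point. Cover the circle by $C_Ke^t$ arcs, each of which is sent into $I_0$ by a conformal map onto $\HH$ that sends $K$ into $\{|z|\ge e^t\}$. The event in question has probability at most $C_Ke^tP(E_t)$, which tends to zero. So $\mathsf P(h')$ holds, contrary to $h'>h_*$. Therefore (H) is false.

By scaling, almost surely no set $T=W[0,t]$ contains a conducting continuum with more than one point. Let $A$ be an annulus and let $r$ be less than a quarter of its width. Every continuum in $T\cap A$ that crosses $A$ meets $U_r(T)$. By compactness in the Hausdorff metric, finitely many of the discs forming $U_r(T)$ suffice for this. So each crossing of $A$ crosses one of finitely many resistive annuli. By (E3), $A$ is resistive.

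The number $s<\rho$ and the sequence of meshes were arbitrary. This proves the convergence in probability for $W[0,t]$. For several independent paths, discard short initial segments that miss $A$, and truncate at a large time. The remaining segments are jointly absolutely continuous with respect to separated segments of one Brownian motion. Monotonicity in $T$ completes the proof. \qed

\section{Near contacts}

In this section we show that thickening the Brownian path does not change its exponent. Fix an integer $t\le N$, and put $T=W[0,t]$ and $w=(\log N)^2$. Let $T^w$ be the closed $w$-neighbourhood of $T$. The mesh is $1$ throughout, and all estimates are uniform in $t$. Fix $0<\theta<1$ and $0<\eps\le\theta/100$.

\subsection{A circuit or a good zone}

For $x\in\Z^2$, the \emph{zone} of radius $R$ is $A(x;2R,4R)$. It is \emph{good} for $T$ if the following hold.
\begin{itemize}
\item[(G1)] $\Lambda_1(A(x;2.8R,3.2R);T)\ge R^{\rho-\eps}$.
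\item[(G2)] Any two points of $T\cap A(x;2.4R,3.6R)$ at distance at most $R^{1/2}$ are joined by a continuum in $T$ of diameter at most $R^{0.9}$.
\end{itemize}
A \emph{firm loop} in an annulus is a subpath such that every curve within uniform distance $w$ of it contains a circuit in that annulus. A \emph{passage} of radius $R$ is a Brownian motion started on the circle of radius $R$ about $x$, stopped on the circles of radii $R/8$ and $8R$, and conditioned on its endpoint.

\begin{lem}\label{zone}
Let $R\ge N^{\theta/2}$, and consider the union of $M$ independent passages of radius $R$ or $8R$. As $N\to\infty$, the following hold uniformly in $R$ and the endpoints.
\begin{itemize}
\item[\rm(a)] For fixed $M$, the zone of radius $R$ is good with probability tending to one.
\item[\rm(b)] Uniformly in $M$, with probability tending to one, this zone is good or contains a firm loop.
\end{itemize}
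\end{lem}

\begin{proof}
Each passage makes a firm loop with probability at least $c$. It is enough that it closely follows a fixed curve that goes round the zone and crosses itself transversally. So (b) follows from (a).

The starting and stopping circles are at distance of order $R$ from the zone. By the Harnack principle, the law of the trace of a passage in the zone is at most $C$ times that for an unconditioned motion from a fixed starting point. So we may take the paths to be unconditioned. Then (G1) follows from Theorem \ref{rsw} and scaling.

For (G2), let $y$ range over the $O(R)$ points near the zone of a grid with spacing $R^{1/2}$. Consider the maximal subpaths in $B(y,R^{0.9}/2)$ that meet $B(y,3R^{1/2})$. With probability tending to one, there are at most $(\log R)^3$ for each $y$. If (G2) fails, two of them are disjoint for some $y$. Each contains two excursions across $A(y;3R^{1/2},R^{0.9}/2)$. Given their endpoints, these excursions are independent. The probability that two of them avoid two others is at most $R^{-0.4\,\xi(2,2)+o(1)}$, where $\xi(2,2)=35/12$ is the Brownian intersection exponent \cite{LSW}. Passing from Brownian motions to such excursions costs only logarithmic factors. Since $0.4\cdot35/12>1$, a union bound finishes the proof.
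\end{proof}

\begin{prop}\label{dich}
W.o.p., for every $x\in\Z^2$ and $r\in[N^\theta,N]$, the annulus $A(x;rN^{-\eps},r)$ contains either a firm loop of $W[0,t]$ or a good zone with radius $R\ge rN^{-\eps}$.
\end{prop}

\begin{proof}
Fix $x$ and $r$, and take the circles about $x$ with radii $8^k\in[rN^{-\eps},r]$. Cut $W$ at its successive visits to different circles. Given the cutting points, the resulting paths are independent. Those starting from a circle other than the two extreme ones are passages.

Fix $m$ and keep the first $m$ paths. Take every second zone, om\-it\-ting the extreme ones. There are $J\ge c\eps\log N$ such zones, and they are conditionally independent. By Lemma \ref{zone}(b), the probability that at most four of them are good or contain a firm loop is at most $J^4\eta_N^{J-4}$, where $\eta_N\to0$. This is smaller than any power of $N$.

W.o.p. fewer than $N^2$ paths are completed by time $t$. The segment before the first cut and the last incomplete path together meet at most four of our zones. A union bound over $m$, $x$ and the possible sets of circles completes the proof. Only polynomially many centres $x$ matter, since a zone that misses $T$ is good.
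\end{proof}

\subsection{Bypassing the contacts}

Let $\mathsf Q(r,\Delta)$ be the following statement. For all $x\in\Z^2$ and $r'\le r$, if $A=A(x;r'N^{-\eps},r')$ contains no firm loop, then
\[
\Lambda_1(A;T^w)\ge (r')^\rho/\Delta .
\]

\begin{lem}\label{step}
W.o.p. the following holds for all $\Delta\ge1$ and $R\in[N^{\theta/2},N]$. If $\mathsf Q(R^{0.95},\Delta)$ holds, then every good zone $Z$ of radius $R$ satisfies
\[
\Lambda_1(Z;T^w)\ge R^\rho N^{-13\eps}/\Delta .
\]
\end{lem}

\begin{proof}
Cut $[0,t]$ into intervals of length $\ell^2$, for each dyadic $\ell$. By (S2), (B1) and Proposition \ref{upper}, we may assume the following about the resulting pieces. Each has diameter at most $\ell N^\eps$. At most $N^\eps$ of them meet any disc of radius $10\ell$. Any two points of a piece are joined within it by a random continuum of energy at most $N^\eps\ell^\rho$. The rest of the proof is deterministic.

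Let $\gamma\subset T^w$ be a random continuum crossing $Z$, which has centre $x$. Replace it by a subcontinuum that crosses $A(x;2.6R,3.4R)$ and lies inside. For a unit square $Q$ meeting this annulus and $T^w$, let $x_Q$ be its lower left corner, and put $V_Q=T\cap B(x_Q,2w)$. Squares sharing a point of $\gamma$ have intersecting sets $V_Q$. Let $\ell(Q)$ be the least dyadic number $\ell\ge N^{2\eps}$ such that $V_Q$ lies in one component of $T\cap B(x_Q,\ell)$. By (G2), $\ell(Q)\le R^{0.95}$.

For each dyadic $\ell$, tile the plane with squares $P$ of side $\ell$. Let $q(P)$ be the $\nu$-probability that $\gamma$ meets a unit square $Q\subset P$ with $\ell(Q)=\ell$. Let $e(P)$ be the part of the energy of $\gamma$ that comes from squares within distance $2\ell$ of $P$. We claim that
\begin{equation}\label{use}
q(P)^2\le CN^{8\eps}\Delta\,\ell^{-\rho}e(P)\ \text{ at the lowest level},\qquad q(P)^2\le CN^{4\eps}\Delta\,\ell^{-\rho}e(P)\ \text{ otherwise}.
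\end{equation}
At the lowest level, $\ell<2N^{2\eps}$ and $q(P)^2\le\ell^2e(P)$, which suffices since $\rho\le2$.

At a higher level, $T$ has no circuit in $A_Q=A(x_Q;\ell N^{-\eps}/2,\ell/2)$. Indeed $T$ is connected, so such a circuit would join all the components of $T\cap B(x_Q,\ell/2)$ that meet $V_Q$. Thus $\mathsf Q$ applies to $A_Q$. The relevant squares in $P$ are covered by the inner discs of $CN^{2\eps}$ of these annuli. If $\gamma$ meets one of these discs, it crosses the corresponding annulus. Now \eqref{use} follows from (E3).

We next build a crossing in $T$. For each $P$, take the pieces of duration $\ell^2$ that come within $2\ell$ of $P$. Their union has at most $N^\eps$ components. Any two points of a component are joined within it by a random continuum of energy at most $N^{3\eps}\ell^\rho$, by (E1). If $Q\subset P$ and $\ell(Q)=\ell$, then $V_Q$ lies in one of these components, which we call $Y(Q)$ and label by $P$.

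The sets $Y(Q)$, for $Q$ meeting $\gamma$, form a connected family. Choose from it a chain of distinct labelled sets, consecutive ones intersecting, that leads from within $4w$ of the inner circle to within $4w$ of the outer circle. Inside each, join the entry point to the exit point as above. The result is a random continuum $\gamma'\subset T$ that crosses $A(x;2.8R,3.2R)$.

Each component labelled $P$ is used at most once, with probability at most $q(P)$. Its contribution to the profile of $\gamma'$ has squared norm at most $q(P)^2N^{3\eps}\ell^\rho$. At a fixed level, a unit square meets at most $CN^{3\eps}$ labelled components. So the total contribution of a level has squared norm at most
\[
CN^{7\eps}\ell^\rho\sum_Pq(P)^2 .
\]
Also $\sum_Pe(P)\le C\|\gamma\|_1^2$. By \eqref{use}, each higher level contributes at most $CN^{11\eps}\Delta\|\gamma\|_1^2$. At the lowest level we may use $q(P)^2\le\ell^2e(P)$ and $\ell^\rho\le\ell^2$, which gives $CN^{15\eps}\|\gamma\|_1^2$. There are at most $C\log N$ levels, so
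\begin{equation}\label{conv}
\|\gamma'\|_1^2\le\big(N^{12\eps}\Delta+CN^{15\eps}\big)\|\gamma\|_1^2 .
\end{equation}
We may bound the lowest level more simply. There the components can be replaced by the components of $T\cap B(x_Q,\ell)$ containing the sets $V_Q$, used in their entirety. These lie within distance $C\ell$ of $\gamma$, so their union has energy at most $C\ell^4\|\gamma\|_1^2\le CN^{8\eps}\|\gamma\|_1^2$. With this choice the second term in \eqref{conv} is absorbed by the first. Finally $\|\gamma'\|_1^2\ge R^{\rho-\eps}$ by (G1), which proves the lemma.
\end{proof}

\begin{prop}\label{thick}
For each $\theta$ and all sufficiently small $\eps$, the statement $\mathsf Q(N,N^{6\theta})$ holds w.o.p.
\end{prop}

\begin{proof}
A crossing of an annulus of outer radius $r$ meets one of $C(1+r)^2$ squares, so its energy is at least $c(1+r)^{-2}$. Hence $\mathsf Q(N^\theta,N^{5\theta})$ always holds. By Proposition \ref{dich} and Lemma \ref{step}, $\mathsf Q(r^{0.95},\Delta)$ implies $\mathsf Q(r,N^{15\eps}\Delta)$ for $r\le N$ and $\Delta\ge N^{5\theta}$. We reach $r=N$ after a number $J(\theta)$ of steps that depends only on $\theta$. Take $\eps\le\theta/(100J(\theta))$.
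\end{proof}

\section{Proofs of the main theorems}

We now return to the lattice. All four theorems rest on the following uniform estimate.

\subsection{Simple random walk}

\begin{prop}\label{master}
For every $\eps>0$, w.o.p. the following hold for all intervals $I\subset[0,N]$.
\begin{itemize}
\item[\rm(a)] $R_I(x,y)\le N^\eps|I|^{\rho/2}$ for all vertices $x,y$ of $S(I)$.
\item[\rm(b)] Let $x\in\Z^2$ and $r\le N$. If $S(I)$ has no circuit in $A(x;rN^{-\eps},r)$, then the resistance in $S(I)$ between $B(x,rN^{-\eps})$ and $\{|y-x|\ge r\}$ is at least $N^{-\eps}r^\rho$.
\end{itemize}
\end{prop}

\begin{proof}
Part (a) is Proposition \ref{upper} with (B2). For (b), use the coupling (S1), so that $S(I)\subset W(I)^w$. If $S(I)$ has no circuit in an annulus, then $W(I)$ has no firm loop there. A unit current flow has no cycles. So it is the mean of a random path that uses each edge with probability equal to the current in it. Each unit square meets boundedly many edges. Hence the resistance across an annulus $A$ is at least $c\Lambda_1(A;W(I)^w)$. Apply Proposition \ref{thick} with $\theta=\eps/7$, and take a union bound over $I$.
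\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $N=n^3$. W.o.p. $\tau_n\le n^{2+\eps}$, so part (a) gives the upper bound. Before its last step the path lies in $B(0,n)$, so it has no circuit around $x=S(\tau_n)$. Part (b) with $r=n/2$ gives the lower bound. The almost sure statement follows by Borel--Cantelli. The statement about the mean follows since $R_n\le Cn^2$. We showed $\rho\ge3/4$ in Proposition \ref{upper}. Since $R_n$ is at most the length of the loop-erasure, $\rho\le5/4$ by \cite{Ke,La14}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Take $N=n^2$. The upper bound is Proposition \ref{master}(a). For the lower bound, consider the zones of radii $8^{-2k}an$, $1\le k\le5$, centred on a grid of spacing about $8^{-11}an$. Up to an event of arbitrarily small probability, only boundedly many centres matter.

Fix a centre, and cut $W[0,n^2]$ at circles as in Proposition \ref{dich}, including two further circles on each side. The number of passages is tight. The first and last incomplete paths meet at most four of the five zones. By Lemma \ref{zone}(a), with probability tending to one every centre has a good zone.

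If $|x-y|\ge an$, the zones about the centre nearest to $x$ separate $x$ from $y$. Lemma \ref{step} and Proposition \ref{thick}, with $\theta$ small, give $R_{[0,n^2]}(x,y)\ge n^{\rho-\eps}$.
\end{proof}

\subsection{The non-intersecting walk}

We use three facts from \cite{Sh18b}, which are recalled in \cite[Sections 3--5]{Sh18a}.
\begin{itemize}
\item Up to their exits from $B(0,n)$, the two halves of $\overline S$ have a law bounded by $Cn^{5/4}$ times that of two independent walks.
\item The probability that a half returns to $B(0,r)$ after leaving $B(0,n)$ is at most $C(r/n)^{1/2}$.
\item Almost surely $\overline T_n=n^{8/3+o(1)}$.
\end{itemize}

Two independent walks placed back to back form one simple random walk. By the first fact, Proposition \ref{master} and (S2) hold w.o.p. for $\overline S$ up to its exits from $B(0,n)$, with $N=2n^3$. So do the bounds $n^{2\pm\eps}$ on the exit times. Take $n=r^{1+\eps}$ with $r$ dyadic. By the second fact and Borel--Cantelli, almost surely for large $r$ neither half returns to $B(0,r)$ after leaving $B(0,n)$.

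The graph $\overline{\mathcal G}$ has no circuit around the origin. Such a circuit would belong to one half, and the other half would have to cross it. Write $\overline R$ for resistance in $\overline{\mathcal G}$, and let $V_r$ be its set of vertices in $B(0,r)$. We conclude that, almost surely,
\begin{equation}\label{three}
|V_r|=r^{2+o(1)},\qquad \max_{y\in V_r}\overline R(0,y)\le r^{\rho+o(1)},\qquad \overline R(0,V_r^c)\ge r^{\rho-o(1)} .
\end{equation}
Moreover $V_r$ is visited only at times $|k|\le r^{2+o(1)}$.

\begin{proof}[Proof of Theorem \ref{T3}]
Proposition \ref{master}(a) gives the upper bound $\overline T_n^{\,\rho/2+o(1)}$. By the last remark, $|\overline S(\overline T_n)|\ge\overline T_n^{\,1/2-o(1)}$. So \eqref{three} and Rayleigh monotonicity give the matching lower bound. Finally $\overline T_n=n^{8/3+o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
We follow the standard method of \cite{BCK,KM}. Let $\sigma_r$ be the exit time from $V_r$, and let $g_r$ be the corresponding Green function. By \eqref{three}, $\overline R(y,V_r^c)\le r^{\rho+o(1)}$ for all $y\in V_r$. Hence $\max_yE^y(\sigma_r)\le r^{2+\rho+o(1)}$.

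We have $g_r(0,0)=\overline R(0,V_r^c)$ and $|g_r(0,0)-g_r(0,y)|^2\le\overline R(0,y)\,g_r(0,0)$. So $g_r(0,y)\ge g_r(0,0)/2$ on $V_{r^{1-\eps}}$ for large $r$. This gives $E^0(\sigma_r)=r^{2+\rho+o(1)}$.

Let $p_t$ be the heat kernel. The usual resistance estimate \cite{BCK,KM} is
\[
p_{2t}(0,0)\le C\Big(\frac1{|V_r|}+\frac1t\max_{y\in V_r}\overline R(0,y)\Big).
\]
With $t=r^{2+\rho}$, this is the required upper bound. For $t=r^{2+\rho-\eps}$, the Markov property gives
\[
P^0(\sigma_r>t)\ge\frac{E^0(\sigma_r)-t}{\max_yE^y(\sigma_r)}=r^{-o(1)} .
\]
By Cauchy--Schwarz, $p_{2t}(0,0)\ge cP^0(\sigma_r>t)^2/|V_r|=r^{-2-o(1)}$. Let $\eps\to0$.
\end{proof}

\section{Discussion}

One exponent $\rho$, defined from Brownian motion, has been shown to describe:
\begin{itemize}
\item the resistance between the ends of a planar walk, with deviations of superpolynomially small probability;
\item the resistance between all macroscopically separated points of its trace;
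\item the growth of resistance along the cut points of the non-intersecting walk, and the spectral dimension of its trace.
\end{itemize}

The value of $\rho$ remains unknown. Theorem \ref{rsw} concerns a bounded number of strands and gives no rate. This is enough near the origin of $\overline S$, where there are no circuits. A typical point of a finite trace is surrounded by a logarithmic number of strands, so the heat kernel there would need a quantitative version.

For planar critical percolation and conformal loop ensembles, scaling limits of resistance and of random walk are now known \cite{DMMY,MY}. Our estimates allow subpolynomial errors and do not give such a limit. They do suggest the following.

\begin{con}
The metric $n^{-\rho}R_{[0,n^2]}$ converges in law, jointly with the rescaled walk, to a nondegenerate resistance metric that is a function of the Brownian path.
\end{con}

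\end{document}
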